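\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\title{First order deconfinement in Yang--Mills matrix\\ quantum mechanics with many matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Sa}{\mathcal S}
\newcommand{\La}{\mathcal L}
\newcommand{\pt}{\mathsf E}
\newcommand{\e}{\varepsilon}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\maketitle

\begin{abstract}
We consider the gauged quantum mechanics of $D$ Hermitian $N\times N$ matrices with the Yang--Mills potential $-\sum\Tr[X_i,X_j]^2$ and a mass $m\ge0$. The case $m=0$ is the bosonic BFSS model. For every sufficiently large $D$ and every value of the coupling, we prove that the large $N$ free energy exists around the deconfinement temperature and that the transition is of first order. The Polyakov loop jumps from $0$ to a value close to $1/2$, a gap opens at once in the spectrum of the holonomy, and there is a latent heat of order $N^2$.

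This disproves the prediction, derived from the $1/D$ expansion, that above a critical value of $D$ the model has a second order transition followed by a third order one. The proof combines operator norm bounds that are uniform in the mass, a contraction property of the Schwinger--Dyson equation for Wick moments, and a convergent expansion in planar diagrams.
\end{abstract}

\section{Introduction}

When Yang--Mills theory in $D+1$ dimensions is reduced to the time direction and a mass is added, one obtains the Hamiltonian
\begin{equation}\label{H}
H=-\frac1{2N}\Delta+N\Tr\Big(\frac{m^2}2\sum_{j=1}^DX_j^2+\lambda V(X)\Big),\qquad V(X)=-\frac14\sum_{i,j=1}^D[X_i,X_j]^2 .
\end{equation}
It acts on functions of $D$ traceless Hermitian $N\times N$ matrices. Here $\Delta$ is the Laplacian of the inner product $\Tr AB$, $m\ge0$, and $\lambda>0$ is the 't~Hooft coupling. The unitary group acts by simultaneous conjugation, and we call $\pi$ the resulting representation. Physical states are the invariant ones, so the partition function is the Haar integral
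\begin{equation}\label{Z}
Z_N(\beta)=\int_{U(N)}\Trace\big(e^{-\beta H}\pi(U)\big)\,dU .
\end{equation}
It is finite even for $m=0$, although the potential then vanishes on all commuting tuples (see \cite{Si}). The integrand is positive by the Feynman--Kac formula. Once normalized, it is the law of a random unitary matrix $U$, the \emph{holonomy}. If $\mu$ is the spectral measure of $U$, the numbers $u_n=\int z^nd\mu(z)$ are the \emph{Polyakov loops}.

At large $N$ the measure $\mu$ should be uniform at low temperature (confinement) and supported on an arc at high temperature. Aharony, Marsano, Minwalla, Papadodimas and Van Raamsdonk \cite{AMMPV} described two ways of passing from one regime to the other. They are distinguished by the sign of the coefficient of $|u_1|^4$ in the effective action of $\mu$. If it is negative, there is a first order transition at which $|u_1|$ jumps. If it is positive, a second order transition leads to a non-uniform measure with full support, and the gap opens later, in a third order transition. For the model \eqref{H} the question is tied to the transition between black strings and black holes \cite{AMMW}, where the intermediate phase corresponds to a stable non-uniform string.

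A formal three-loop computation at large mass gives a first order transition \cite{AMMPVW}. The massless model has no weak coupling parameter. Early simulations at $D=9$ found two transitions \cite{KNT}. Mandal, Mahato and Morita \cite{MMM} then extended the $1/D$ expansion of \cite{HNT} to this model, and concluded that for large $D$ there is a second order transition followed by a third order one. Later simulations found a single first order transition for values of $D$ up to $25$ \cite{AMT,BBH}. These findings have been reconciled by conjecturing a critical dimension above which the transition is of second order, as happens for black strings. Morita and Yoshida \cite{MY} studied this conjecture with a variational scheme. It gives a first order transition for all $D$ at two loops, and a critical dimension between $35$ and $36$ at three loops. We know of no rigorous determination of the order for any $D\ge2$ and $\lambda>0$.

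We prove that for all large $D$ the transition is of first order, whatever $m\ge0$ and $\lambda>0$ are. Hence there is no dimension above which it is of second order. In the massless model the coefficient of $|u_1|^4$ at the transition is asymptotic to $-\log D/(15D)$, whereas \cite{MMM} gives $+\log D/(3D)$. The reason is that the dynamically generated mass is a function of $U$, and is not a scalar when $\mu$ is non-uniform (Remark \ref{rmkMMM}).

We identify the large $N$ limit as the unique bounded solution of a Schwinger--Dyson equation, and this solution as a generating function of planar maps. This scheme is due to Guionnet and Maurel-Segala \cite{GM}. From Guionnet and Shlyakhtenko \cite{GS} we take the principle that operator norm bounds, together with a contraction valid for complex couplings, give uniqueness and analyticity beyond small coupling. Two features of \eqref{H} make this work down to $m=0$. The fluctuations of the matrices generate a mass, which in turn bounds their norms. Moreover, after Wick ordering with respect to that mass, the Schwinger--Dyson equation is a contraction.

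\subsection{Setting, notation and main results.}

Let $\omega>0$ solve $\omega^3=m^2\omega+\lambda(D-1)$. Rescaling $X$ shows that $H(m,\lambda)$ is unitarily equivalent to $\omega H(m/\omega,\lambda/\omega^3)$. We take $\omega$ as the unit of energy, so that
$$m^2=1-g,\qquad\lambda=\frac g{D-1},\qquad g\in(0,1].$$
The bosonic BFSS model is the case $g=1$. We put
$$x=e^{-\beta},\qquad J=[\log D-1,\log D+1],\qquad\eta=D^{-1/4}.$$
For a probability measure $\mu$ on the unit circle we write
$$\rho=|u_1|,\qquad\sigma^2=\sum_{n\ge2}\frac{|u_n|^2}n .$$
For matrices, $\tr=N^{-1}\Tr$, $\|A\|_\infty$ is the operator norm, $\|A\|_p=(\tr|A|^p)^{1/p}$ and $\|A\|_{HS}=(\Tr A^*A)^{1/2}$. The letters $C,c$ denote positive absolute constants which may change from line to line.

Our first result describes the effective action of the holonomy.

\begin{theo}\label{action}
There is an absolute constant $D_0$ such that the following holds for $D\ge D_0$ and $g\in(0,1]$. There are a number $e_0$ and, for $\beta\in J$, a lower semicontinuous function $I_\beta$ of $\mu$, finite exactly when $\sigma<\infty$, such that
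$$f(\beta):=\lim_{N\to\infty}\frac1{N^2}\log Z_N(\beta)=-\beta e_0-\min I_\beta .$$
The spectral measure of the holonomy satisfies a large deviation principle with speed $N^2$ and rate $I_\beta-\min I_\beta$. When $\sigma<\infty$,
\begin{equation}\label{landau}
\big|I_\beta(\mu)-(A\rho^2+\sigma^2-B\rho^4)\big|\le\eta\,(\sigma^2+B\rho^4),
\end{equation}
where $A=A(\beta)$ and $B=B(\beta)$ do not depend on $\mu$, and
$$A=1-Dx+O(D^{-4/5}),\qquad B=\frac{g^2}{(2+g)(4+g)}\,\beta Dx^2 .$$
\end{theo}

We shall see that $A$ has a single zero $\beta_H$ in $J$. This is the Hagedorn point, where the uniform measure stops being a local minimum. The transition takes place before this point is reached. In the next statement $o_D(1)$ tends to zero as $D\to\infty$, uniformly in $g$.

\begin{theo}\label{main}
Let $D\ge D_0$ and $g\in(0,1]$. There is $\beta_c$ in the interior of $J$ with the following properties.
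\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For $\beta\in J$ with $\beta>\beta_c$, the uniform measure is the only minimizer of $I_\beta$. For every $\beta\in[\beta_c,\infty)$ the limit $f(\beta)$ exists and equals $-\beta e_0$.
\item For $\beta\in J$ with $\beta<\beta_c$, every minimizer has $\rho^2>\frac14-\eta$ and has a gap in its support.
\item At $\beta_c$ the uniform measure is a minimizer, and there are others. All the others have a gap and satisfy $\rho=\frac12+o_D(1)$.
\item The energy is discontinuous: $f'(\beta_c+)-f'(\beta_c-)=\frac14+o_D(1)$.
\item One has $\beta_H=\log D+O(D^{-4/5})$ and
$$\beta_c-\beta_H=(1+o_D(1))\,\frac{g^2}{4(2+g)(4+g)}\,\frac{\log D}D .$$
\end{enumerate}
\end{theo}

In the original units, the bosonic BFSS model thus deconfines at a temperature asymptotic to $(\lambda D)^{1/3}/\log D$, with latent heat asymptotic to $\frac14(\lambda D)^{1/3}N^2$. The constant $D_0$ given by the proof is very large, and we have not computed it. We prove nothing for $D<D_0$, and in particular nothing for $D=9$.

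Sections \ref{secnorm} and \ref{secmean} contain the a priori estimates. Section \ref{secSD} establishes the large $N$ limit at fixed holonomy. Theorem \ref{action} is proved in Section \ref{secdiag} and Theorem \ref{main} in Section \ref{sectrans}. Throughout, $D$ is larger than an absolute constant, which we increase finitely many times.

\section{Path measures and bounds on the operator norm}\label{secnorm}

In this section we write \eqref{Z} as a path integral and show that the matrices are bounded, uniformly in $N$, in $D$ and in the mass.

Let $\Pi X=(\tr X)1$. We add to each $X_j$ a decoupled scalar part which is a harmonic oscillator of frequency one. The $X_j$ then range over all Hermitian matrices. Fix $U$ and put $G(t)=\frac12e^{-|t|}$. Let $\PP_0$ be the centered Gaussian law on continuous paths $X(t)$, $t\in\R$, with covariance
\begin{equation}\label{cov}
\E_0\big[\Tr(AX_i(s))\,X_j(t)\big]=\frac{1_{i=j}}N\sum_{n\in\Z}G(t-s-n\beta)\,U^nAU^{-n}.
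\end{equation}
These paths satisfy $X(t+\beta)=UX(t)U^{-1}$. Define
$$\Sa=N\int_0^\beta\Tr\Big(\lambda V(X)-\frac g2\sum_j(X_j-\Pi X_j)^2\Big)dt,\qquad W_N(U)=\frac1{N^2}\log\E_0\,e^{-\Sa}.$$
The Feynman--Kac formula and the character of the harmonic oscillator give
\begin{equation}\label{FK}
Z_N(\beta)=\big(2\sinh\tfrac\beta2\big)^D\int\exp N^2\Big(-\frac{\beta D}2+\sum_{n\ge1}\frac{Dx^n}n|\tr U^n|^2+W_N(U)\Big)dU .
\end{equation}

We assume $g<1$ until the end of Section \ref{secSD}, where $g=1$ is recovered by continuity. Let $\PP$ be the probability measure proportional to $e^{-\Sa}\PP_0$. It is invariant under time shifts. We write $\E_j$ for the conditional expectation given $(X_k)_{k\ne j}$. Since $\Sa$ is quadratic in $X_j$, the conditional law of $X_j$ is centered Gaussian with covariance $N^{-1}K_j^{-1}$, where
$$K_j=-\partial_t^2+M_j(t),\qquad M_j(t)=1-g+g\Pi+\lambda\sum_{k\ne j}[X_k(t),[X_k(t),\,\cdot\,]].$$
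The operator $K_j$ acts on paths with the above twisted periodicity.

If $M(t)\ge\gamma>0$ is a bounded self-adjoint matrix potential, the Feynman--Kac formula shows that the Green function $\mathbf G$ of $-\partial_t^2+M$ on the line satisfies
\begin{equation}\label{green}
\|\mathbf G(s,t)\|_\infty\le\frac1{2\sqrt\gamma}\,e^{-\sqrt\gamma|s-t|}.
\end{equation}
Let $\mathbf G_j$ be this Green function for $M=M_j$. The conditional covariance of $X_j(s)$ is $N^{-1}C_j(s)$, where
\begin{equation}\label{images}
C_j(s)=K_j^{-1}(s,s)=\sum_{n\in\Z}\mathbf G_j(s,s+n\beta)\,\mathrm{Ad}_U^n .
\end{equation}
In particular $\|C_j(s)\|_\infty\le2/\gamma$ if $M_j\ge\gamma$, $\gamma\le1$ and $\beta\ge1$.

\begin{lem}\label{norm}
Let $R=\max_j\sup_t\|X_j(t)\|_\infty$. There are absolute constants $R_0,\gamma_0>0$ such that for $\beta\ge1$, $N\ge N_0(D,\beta)$, all $U$ and all $g\in(0,1)$,
$$\PP(R>r)\le r^{-N}\quad(r\ge R_0),\qquad\PP\big(M_j(t)\ge\gamma_0\text{ for all }j,t\big)\ge1-2R_0^{-N}.$$
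\end{lem}

\noindent{\bf Proof.} Let $r$ exceed a large absolute constant. We show that $R\le r$ forces $M_j\ge cr^{-3/2}$, and that this forces $R\le r/2$.

\medskip
{\it Step 1: Oscillation in time.} Cover $[0,\beta]$ by intervals of length $r^{-3}$, and call their left endpoints grid times. Since $K_j\ge-\partial_t^2$, the conditional covariance of $X_j(t)-X_j(s)$ is at most $|t-s|/N$ for $|t-s|\le\beta$. Apply the inequalities of Dudley and Borell to $\langle v,X_j(t)v\rangle$, for $v$ in a $\frac14$-net of the unit sphere. Outside an event of probability at most
$$2D(\beta r^3+1)\,9^{2N}e^{-cNr}\le r^{-2N},$$
each $X_j$ stays, on each interval, within $1/r$ in operator norm of its value at the grid time.

\medskip
{\it Step 2: Off-diagonal blocks are not small.} Fix $j$, a time $s$, and orthogonal projections $P,P'$ with $PP'=0$, of ranks $p\ge1$ and $p'\ge N/2$. Put $\delta^2=(D-1)p\,r^{-3/2}$ and
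$$E=\Big\{R\le r,\ \sum_{k\ne j}\|PX_k(s)P'\|_{HS}^2\le\delta^2\Big\}.$$
The space of tuples $a=(a_k)_{k\neq j}$ with $a_k=Pa_kP'$ has real dimension $d=2pp'(D-1)\ge pN(D-1)$. We claim that
\begin{equation}\label{small}
\PP(E)\le(Cr^{-1/4})^d\le r^{-pN(D-1)/5}.
\end{equation}

The set where all $\|a_k\|_\infty\le r^{-1/2}$ has volume at least $(c/Nr)^{d/2}$. Indeed, a tuple with independent Gaussian entries of variance $c/Nr$ belongs to it with probability at least $2^{-D}$. A Euclidean ball of radius $2\delta$ has volume at most $(C\delta^2/d)^{d/2}$. So this set contains at least $(cr^{1/4})^d$ tuples at mutual distances larger than $2\delta$.

For each of them let $\varphi_a(t)=(1-r|t-s|)_+(a+a^*)$, extended by twisted periodicity, with zero $j$-th component. The sets $E+\varphi_a$ are pairwise disjoint, and so are the sets $E-\varphi_a$. Since $\lambda D\le2$, for $X\in E$ both the second difference $\Sa(X+\varphi_a)+\Sa(X-\varphi_a)-2\Sa(X)$ and the squared Cameron--Martin norm of $\varphi_a$ are at most
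$$CN\int_0^\beta\big(\|\varphi_a'\|_{HS}^2+r^2\|\varphi_a\|_{HS}^2\big)dt\le CNp(D-1)\le Cd .$$
The Cameron--Martin formula and the arithmetic-geometric mean inequality therefore give
$$\PP(E+\varphi_a)+\PP(E-\varphi_a)\ge2e^{-Cd}\,\PP(E).$$
Summing over $a$ proves \eqref{small}.

\medskip
{\it Step 3: A lower bound on $M_j$.} Call a pair $(P,P')$ as above admissible if $\rank(1-P')\le8p$. For given ranks, such pairs are described by isometries with at most $8p$ columns. These have an $r^{-2}$-net, in operator norm, of cardinality at most $r^{40pN}$. Apply \eqref{small} to all ranks, all points of the nets, all $j$ and all grid times. For $D\ge300$ the total probability is at most $r^{-2N}$.

On $\{R\le r\}$ and outside the event of Step 1, moving to the net and to the grid changes $PX_k(s)P'$ by at most $C\sqrt p/r$ in Hilbert--Schmidt norm. Hence, on $\{R\le r\}$ and outside an event of probability $2r^{-2N}$,
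\begin{equation}\label{mix}
\frac1{D-1}\sum_{k\ne j}\|PX_k(s)P'\|_{HS}^2\ge\kappa\rank P,\qquad\kappa=\tfrac14r^{-3/2},
\end{equation}
for all $j$, all $s$ and all admissible pairs.

We turn \eqref{mix} into a spectral gap by Maz'ya's dyadic truncation \cite{Ma}. Let $Y$ be Hermitian with eigenvalues $y_a$. In an eigenbasis of $Y$,
$$\mathcal D(Y):=\frac1{D-1}\sum_{k\ne j}\|[X_k(s),Y]\|_{HS}^2=\frac1{D-1}\sum_{k\ne j}\sum_{a,b}|X_k(s)_{ab}|^2(y_a-y_b)^2 .$$
After subtracting a scalar, $Y_+$ and $Y_-$ both have rank at most $N/2$, and $\mathcal D(Y)\ge\mathcal D(Y_+)+\mathcal D(Y_-)$. For $i\in\Z$ let $P_i=1_{Y>2^i}$ and $n_i=\rank P_i$. Call $i$ good if $n_i\le8n_{i+1}$. By \eqref{mix} for the pairs $(P_{i+1},1-P_i)$,
$$\mathcal D(Y_+)\ge\kappa\sum_{i\text{ good}}4^in_{i+1}.$$
The sum of $4^in_{i+1}$ over the other indices is at most $\frac18\sum_i4^in_i=\frac12\sum_i4^in_{i+1}$. Also $\sum_i4^in_{i+1}\ge\|Y_+\|_{HS}^2/16$. Treating $Y_-$ in the same way, we get $\mathcal D(Y)\ge\frac\kappa{32}\|Y-\Pi Y\|_{HS}^2$. Since $\lambda(D-1)=g$, this gives
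$$M_j(s)\ge\gamma_r:=r^{-3/2}/128 .$$

\medskip
{\it Step 4: Conclusion.} The event that $M_j(t)\ge\gamma_r$ for all $t$ depends only on $(X_k)_{k\ne j}$, and on it $C_j(s)\le2/\gamma_r$. The conditional probability of $\|X_j(s)\|_\infty>r/4$ is then at most $2\cdot9^{2N}e^{-cN\sqrt r}$. Sum over $j$ and over grid times, and use Steps 1 and 3. This gives
$$\PP(r/2<R\le r)\le3r^{-2N}\le r^{-N}.$$
Summing over dyadic multiples of $r$ proves the first bound. The second follows from the first and from Step 3 with $r=R_0$.
\hfill$\square$

\section{The mean field and bounds on Wick moments}\label{secmean}

We now show that for large $D$ the measure $\PP$ is close to $\PP_0$, in a sense that controls words of all lengths at once.

In this section and the next we fix $D$, $\beta\in J$, $g\in(0,1)$ and a sequence of unitaries $U=U_N$ whose spectral measures converge to $\mu$. We write $o(1)$ for a random variable which tends to zero in every $L^p$ as $N\to\infty$, all other data being fixed. All the variables below are bounded by polynomials in $R$ whose coefficients do not depend on $N$. By Lemma \ref{norm}, convergence in probability is thus enough, and we may work on the event where $R\le R_0$ and all $M_j\ge\gamma_0$. By dominated convergence, $o(1)$ terms may be summed and integrated against fixed integrable weights.

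Since $K_j\ge-\partial_t^2+1-g$, the Gaussian Poincar\'e inequality shows that the normalized traces below differ from their conditional expectations $\E_j$ by $o(1)$. In particular, the trace of a monomial of odd degree in some $X_j$ is $o(1)$.

Define
$$Q=\frac1D\sum_kX_k^2-\frac12,\qquad F_j=\lambda\sum_{k\ne j}\big(X_k^2X_j+X_jX_k^2-2X_kX_jX_k\big)-gX_j .$$

\begin{lem}\label{force}
There is an absolute constant $c>0$ such that for all $p<\infty$, all $j$ and all $t$,
$$\|Q(t)\|_p+\|F_j(t)\|_p\le D^{-c}+o(1).$$
\end{lem}

\noindent{\bf Proof.} We let $A\otimes B$ act on matrices by $Y\mapsto AYB$. The normalized trace on such maps is $\tr\otimes\tr$, and $\pt=\mathrm{id}\otimes\tr$ is a conditional expectation. Both partial traces of $C_j(s)$ equal $\E_j[X_j(s)^2]$. Put $\Gamma_j=\pt(C_j)-\frac12$. We write
\begin{equation}\label{M}
M_j-1=g(Q\otimes1+1\otimes Q)+T_j,\qquad T_j=g\Pi-2\lambda\sum_{k\ne j}X_k\otimes X_k+O(g/D),
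\end{equation}
the error being in operator norm. We have $\pt(\Pi)=N^{-2}$, and $\pt((\sum X_k\otimes X_k)^2)=\sum_{k,l}X_kX_l\tr(X_kX_l)$ has norm at most $CD+o(1)$. Hence
\begin{equation}\label{T}
\|\pt(T_j^2)\|_\infty^{1/2}\le CgD^{-1/2}+o(1).
\end{equation}

\medskip
{\it Step 1: Integration by parts.} Fix a time and let $n\ge2$. The differential of $X_j\mapsto X_jQ^{n-1}$ is
$$\Theta=1\otimes Q^{n-1}+\frac1D\sum_{a+b=n-2}\big(X_jQ^aX_j\otimes Q^b+X_jQ^a\otimes X_jQ^b\big).$$
Gaussian integration by parts gives $\E_j\tr(X_j^2Q^{n-1})=\E_j\tr\otimes\tr(C_j\Theta)$. We use the bound $|\tr\otimes\tr(C_j(A\otimes B))|\le C\|A\|_1\|B\|_1$, remove $\E_j$ by concentration, and average over $j$. The result is
\begin{equation}\label{ibp}
\tr Q^n\le\frac1D\sum_j\tr(\Gamma_jQ^{n-1})+\frac CD\sum_{a+b=n-2}\tr|Q|^a\,\tr|Q|^b+o(1).
\end{equation}

\medskip
{\it Step 2: $Q$ is small in $L^2$.} Let $K_0=-\partial_t^2+1$. Then
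$$\Trace\big((K_j-K_0)(K_j^{-1}-K_0^{-1})\big)=-\Trace\big((M_j-1)K_j^{-1}(M_j-1)K_0^{-1}\big)\le0 .$$
The left side is $N^2\int_0^\beta\tr\otimes\tr\big((M_j(s)-1)(C_j(s)-K_0^{-1}(s,s))\big)ds$, and $K_0^{-1}(s,s)=\frac12+O(x)$. By \eqref{M} and \eqref{T}, we obtain $\int_0^\beta\tr(Q\Gamma_j)\,ds\le C\beta D^{-1/2}+o(1)$. So \eqref{ibp} with $n=2$ gives
\begin{equation}\label{L2}
\int_0^\beta\tr Q(s)^2\,ds\le C\beta D^{-1/2}+o(1).
\end{equation}

\medskip
{\it Step 3: $Q$ is small in every $L^p$.} Let $\mathbf G'$ be the $N\times N$ Green function of $-\partial_t^2+1+gQ(t)$ on the line. Note that $1+gQ\ge\frac12$. The resolvent identity reads
$$\mathbf G_j(s,s)-\mathbf G'(s,s)\otimes1=-\int_\R\mathbf G_j(s,t)\big(g\,1\otimes Q(t)+T_j(t)\big)\big(\mathbf G'(t,s)\otimes1\big)dt .$$
Apply $\pt$ and use $\|\pt(AB)\|_\infty\le\|A\|_\infty\|\pt(B^*B)\|_\infty^{1/2}$. By \eqref{green}, \eqref{T} and \eqref{L2}, the result has norm at most $C\beta^{1/2}D^{-1/4}+o(1)$. The terms $n\ne0$ of \eqref{images} have total norm at most $Cx^{\sqrt{\gamma_0}}$. Finally
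$$\mathbf G'(s,s)-\tfrac12=-g\int_\R\mathbf G'(s,t)Q(t)G(t-s)\,dt .$$
Thus there is $\e=D^{-c}$, independent of $n$, such that
$$\|\Gamma_j(s)\|_n\le\int_\R\frac{e^{-(1+1/\sqrt2)|t-s|}}{2\sqrt2}\,\|Q(t)\|_n\,dt+\e+o(1).$$
The kernel has integral $\sqrt2-1<\frac12$.

Let $y_n$ be the smallest constant such that $\tr|Q(t)|^n\le y_n+o(1)$. It is finite and does not depend on $t$. For even $n$, \eqref{ibp} and H\"older's inequality give
$$y_n\le\tfrac12y_n+\e\,y_n^{1-1/n}+\frac CD\sum_{a+b=n-2}y_ay_b .$$
Either $y_n\le(4\e)^n$, or the first two terms on the right are at most $\frac34y_n$. For odd $a,b$, the Cauchy--Schwarz inequality gives $2y_ay_b\le y_{a-1}y_{b+1}+y_{a+1}y_{b-1}$. With $\e'=16\e^2+C/D$ we get
$$y_{2p}\le\e'^{\,p}+\e'\sum_{a+b=p-1}y_{2a}y_{2b},\qquad y_0=1 .$$
By induction, $y_{2p}$ is at most $(2\e')^p$ times the $p$-th Catalan number. So $y_{2p}\le(8\e')^p$, which is the bound for $Q$.

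\medskip
{\it Step 4: The bound for $F_j$.} We have $F_j=g(QX_j+X_jQ)-2S_j+O(1/D)$, where $S_j=\lambda\sum_{k\ne j}X_kX_jX_k$. The function $\tr S_j^{2p}$ is convex in $X_j$, and $C_j\le C$. So $\E_j\tr S_j^{2p}$ is at most $C^p$ times the same expectation with $X_j$ replaced by an independent GUE matrix. By Wick's formula the latter is, up to $o(1)$, a sum over at most $4^p$ non-crossing pairings. Each term is built from $p$ applications of the completely positive map
$$A\mapsto\lambda^2\sum_{k,l\ne j}X_k\tr(X_kAX_l)X_l .$$
Its norm is attained at $A=1$ and is at most $C/D+o(1)$. Hence $\|S_j\|_{2p}\le CD^{-1/2}+o(1)$.
\hfill$\square$

\medskip
The scalar parts $\Pi X_j$ are independent of the traceless parts and have size $O(1/N)$. This remains true if their frequency is changed from $1$ to $\sqrt{1-g}$, so the change affects traces of polynomials only by $o(1)$. When computing limits of traces we may and do assume that
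$$\Sa=N\int_0^\beta\Tr\Big(\lambda V(X)-\frac g2\sum_jX_j^2\Big)dt .$$
The gradient of this action in $X_j$ is $NF_j$.

A \emph{word of length $\ell$} is a product $X_{j_1}(t_1)\cdots X_{j_\ell}(t_\ell)U^n$ with $t_i\in\R$ and $n\in\Z$. Since $UX(t)=X(t+\beta)U$, products and adjoints of words are words. Wick ordering with respect to $\PP_0$ is $\wick\phi=e^{-\La}\phi$, where $\La$ sums the contractions of all pairs of letters. By \eqref{cov}, a contraction inside one trace is
\begin{equation}\label{contr}
\tr\big(X_j(s)P_1X_j(t)P_2\big)\mapsto\sum_nG(t-s-n\beta)\tr(P_1U^n)\tr(U^{-n}P_2).
\end{equation}
A contraction between two traces carries a factor $N^{-2}$. So $\La$ is a derivation on products of traces up to such terms, and
\begin{equation}\label{mult}
\wick{\prod_i\tr P_i}=\prod_iw_N(P_i)+o(1),\qquad\text{where }w_N(P)=\wick{\tr P}.
\end{equation}
If $P$ has odd length then $w_N(P)=o(1)$.

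\begin{lem}\label{wickbound}
There is an absolute constant $c>0$ such that $|w_N(P)|\le D^{-c\ell}+o(1)$ for every word $P$ of length $\ell$.
\end{lem}

\noindent{\bf Proof.} Let $\phi=(\tr P)^p(\tr P^*)^p$, and let $\mathcal C$ be the covariance of $\PP_0$. Gaussian integration by parts gives
$$\E_0\big[\wick\phi\,e^{-\Sa}\big]=\E_0\big[\phi(\mathcal C\nabla)e^{-\Sa}\big].$$
Hence $\E[\wick\phi]$ is the expectation of a sum over the partitions of the letters of $\phi$. In it, a block of size $r\le4$ is joined by $r$ covariances to the $r$-th derivative of $-\Sa$.

Each term is a ribbon graph, with a white vertex for each trace and a black vertex for each block. Its value is a product of normalized traces, one for each face, times a power of $N$. A component of genus $a$ with $b\ge1$ white vertices carries the power $N^{2-2a-2b}$. Only planar components with one white vertex survive. By \eqref{mult},
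$$\E|w_N(P)|^{2p}=\E\big[\Sigma(P)^p\,\Sigma(P^*)^p\big]+o(1),$$
where $\Sigma(P)$ is the sum over the non-crossing partitions of the letters of $P$, glued in a planar way.

In each of these terms the blocks and the faces form a tree, which we root at a face and evaluate from the leaves. A block of size $r$ at time $t$ supplies a tensor $\sum B_1\otimes\cdots\otimes B_r$ of derivatives of the potential. It acts on the contents $A_2,\dots,A_r$ of its child faces by
$$(A_2,\dots,A_r)\mapsto\sum B_1\tr(B_2A_2)\cdots\tr(B_rA_r).$$
By Lemma \ref{force} we may truncate the spectra of $Q$ and $F_j$ at $\pm2D^{-c}$, at a cost $o(1)$. Each of these multilinear maps then has norm at most $CD^{-c}+o(1)$ for the operator norm, as we check case by case.
\begin{itemize}
\item If $r=1$, the tensor is $F_j$.
\item If $r=2$ and both letters have index $j$, the tensor is $g(Q\otimes1+1\otimes Q)-2\lambda\sum_{k\ne j}X_k\otimes X_k$, up to two elementary tensors of norm $C/D$. The Gram matrix $(\tr X_kX_l)$ has norm at most $C+o(1)$. Therefore $\|\lambda\sum X_k\tr(X_kA)\|_\infty\le(CD^{-1/2}+o(1))\|A\|_\infty$.
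\item In the remaining cases the tensor vanishes unless the letters carry exactly two indices. These then fix both summation indices in $V$. The tensor is a bounded number of elementary tensors of norm at most $C\lambda$.
\end{itemize}
The time integral and the sums over $n$ attached to a block have total weight at most one. There are at most $4^\ell$ non-crossing partitions, each with at least $\ell/4$ blocks. So $|\Sigma(P)|\le D^{-c\ell}+o(1)$, with a smaller $c$. It follows that $\limsup_N\E|w_N(P)|^{2p}\le D^{-2pc\ell}$ for every $p$, which implies the lemma.
\hfill$\square$

\section{The Schwinger--Dyson equation and the large $N$ limit}\label{secSD}

We show here that $W_N$ converges, and that its limit is the sum of the planar perturbation series in $g$, up to and including $g=1$.

\begin{prop}\label{limit}
Let $\beta\in J$. Let $W(\mu)$ be the power series in $g$ whose coefficients are the large $N$ limits of those of the formal expansion of $W_N$. This series converges for $|g|<1.1$. For every $g\in(0,1]$ one has $W_N(U_N)\to W(\mu)$.
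\end{prop}

\noindent{\bf Proof.}

{\it Step 1: The equation.} Let $P$ be a word, and let $\wick P$ be Wick ordered entry by entry. Set
$$\xi=w_N(X_j(s)P)+\int_\R G(t-s)\tr\big(F_j(t)\wick P\big)dt .$$
The first term is the Gaussian divergence of the vector field defined by $\wick P$, and the second corrects it to the divergence for $\PP$. After integrating by parts in $\E[\xi\bar\xi]$, only contractions of $X_j(s)$ with letters of $\bar\xi$ remain. These carry a factor $N^{-2}$, so $\xi=o(1)$.

By Wick's theorem, $\tr(F_j(t)\wick P)$ is the sum of the Wick ordered partial contractions of $\tr(F_j(t)P)$ in which no pair lies inside $P$. Crossing contractions are $o(1)$. With \eqref{mult} we obtain
\begin{equation}\label{SD}
w_N(X_j(s)P)=-\int_\R G(t-s)\sum_\alpha w_N\big(\alpha\cdot F_j(t)P\big)\,dt+o(1).
\end{equation}
Here $\alpha$ runs over the non-crossing partial contractions with no pair inside $P$. It acts by \eqref{contr}, and $w_N$ is applied to each resulting trace. We read each trace starting from its leftmost remaining letter.

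For a function $w$ on words let $|w|_\ell$ be its supremum over words of length $\ell$. Let $\mathcal B$ be the Banach space of functions on words of positive length which are continuous in the times, vanish on odd lengths, and have finite norm
$$\|w\|=\sum_{\ell\ge2}8^\ell|w|_\ell .$$
We extend them by $w(U^n)=u_n$, so that $|w|_0=1$. Since $F_j$ is linear in $g$, the main term on the right of \eqref{SD} defines a map $w\mapsto g\Psi(w)$, with $\Psi$ independent of $g$.

\medskip
{\it Step 2: $g\Psi$ is a contraction.} Let $X_j(s)P$ have length $\ell$. We sort the terms of $\Psi(w)(X_j(s)P)$ according to which letters of $F_j$ are contracted.

(a) \emph{The two letters $X_k$ are contracted with each other.} In $X_kX_jX_k$ this isolates $X_j$ in a word of odd length, and the term vanishes. In $X_k^2X_j+X_jX_k^2$, the part $n=0$ of \eqref{contr} has coefficient $2\lambda(D-1)G(0)=g$. It cancels exactly all the terms coming from $-gX_j$. The part $n\ne0$ has total weight at most $Cx\le C/D$.

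(b) \emph{Some $X_k$ is contracted with a letter of $P$.} This determines $k$. The total weight is at most $C/D$ for each choice of the contracted positions.

(c) \emph{No letter of a cubic monomial is contracted.} These terms contribute at most $4|w|_{\ell+2}$.

(d) \emph{Only the letter $X_j$ of a cubic monomial is contracted.} Write $P=P_1X_j(t')P_2$. The term is the sum over $n$, with weight $-(G*G)(t'-s-n\beta)$, of the average over $k\ne j$ of
$$w(P_1U^n)\,w(U^{-n}P_2X_k^2)+w(X_k^2P_1U^n)\,w(U^{-n}P_2)-2\,w(X_kP_1U^n)\,w(U^{-n}P_2X_k),$$
the words being taken up to rotation and averaged over the time of $X_k$. As $(G*G)(t)=\frac14(1+|t|)e^{-|t|}$, the weights add up to at most $0.26$ in modulus. The first product has a factor of length zero only if $P_1$ has length zero, and the second only if $P_2$ has length zero. All other products have two factors of positive length.

In (a) and (b) there are at most four factors, of total length $\ell$, $\ell-2$ or $\ell-4$. Their lengths determine the contracted positions up to a bounded number of choices. Altogether,
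\begin{equation}\label{major}
|\Psi(w)|_\ell\le4|w|_{\ell+2}+0.52\,|w|_\ell+C\sum_{\substack{a+b=\ell\\a,b>0}}|w|_a|w|_b+\frac CD\sum_{\ell-4\le a_1+\dots+a_4\le\ell}\ \prod_{i=1}^4|w|_{a_i}.
\end{equation}
Hence $\|\Psi(w)\|\le0.6\|w\|+C\|w\|^2+CD^{-1}(1+\|w\|)^4$. The bound \eqref{major} was obtained term by term, so telescoping the products gives the corresponding bound for differences. There is thus an absolute $b_0>0$ such that, for complex $g$ with $|g|\le1.1$, the map $g\Psi$ sends the ball $\|w\|\le b_0$ into itself with Lipschitz constant $\frac34$. Its fixed point $w_g$ satisfies $\|w_g\|\le C/D$. It is analytic in $|g|<1.1$, being a uniform limit of iterates.

\medskip
{\it Step 3: Convergence.} For $g\in(0,1)$ let $d_\ell$ be the supremum, over words $P$ of length $\ell$, of $\limsup_N\E|w_N(P)-w_g(P)|$. It vanishes for $\ell=0$ and for odd $\ell$. By Lemma \ref{wickbound}, both $w_N(P)$ and $w_g(P)$ are bounded by $a_\ell+o(1)$, where $a_\ell=D^{-c\ell}+|w_g|_\ell$ for $\ell\ge1$. For large $D$ we have $\sum_{\ell\ge1}8^\ell a_\ell\le b_0$. Subtract $w_g=g\Psi(w_g)$ from \eqref{SD}. Fatou's lemma and the estimate of Step 2 give
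$$\sum_\ell8^\ell d_\ell\le\frac34\sum_\ell8^\ell d_\ell<\infty .$$
So all $d_\ell$ vanish. Wick's theorem expresses each $\tr P$ as a polynomial in Wick moments, up to $o(1)$. Hence $\E\tr P$ converges to a function of $g$ which is analytic in $|g|<1.1$.

The integration by parts of Step 1 also holds order by order in formal perturbation theory. In that setting expectations of products of traces converge and factorize coefficient by coefficient, and the limits are sums over planar diagrams \cite{BIPZ}. These limits therefore solve $w=g\Psi(w)$ as formal power series. The formal solution is unique, so it is the Taylor series of $w_g$.

Finally $W_N=0$ at $g=0$, and $\partial_gW_N=-\E[\Sa]/(gN^2)$. By Lemma \ref{norm} this derivative is bounded uniformly in $g\in(0,1)$ and $N\ge N_0$. We have shown that it converges to the sum of the planar series for $\partial_gW$. Since $\Sa$ is linear in $g$, the function $W_N$ is continuous on $[0,1]$, by Fatou's lemma and dominated convergence. Integrating in $g$ proves the proposition.
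\hfill$\square$

\section{Summation of the planar diagrams}\label{secdiag}

In this section we isolate the diagrams which determine the order of the transition, bound all the others, and deduce Theorem \ref{action}.

\subsection{The expansion.}

We have $\Tr V=\frac14\sum v_{abcd}\Tr X_aX_bX_cX_d$, where
$$v_{abcd}=\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{bc}-2\delta_{ac}\delta_{bd}.$$
A \emph{diagram} is a rooted connected $4$-regular planar map, with a pairing of the four half-edges at each vertex. A vertex is a \emph{crossing} if opposite half-edges are paired. The pairings assemble the edges into closed curves, which we call \emph{loops}. The \emph{degree} of a loop is its number of edges. We write $k$, $k_\times$ and $L$ for the numbers of vertices, crossings and loops.

The \emph{loop graph} has the loops as its vertices. Each vertex of the diagram is an edge of the loop graph, joining the two possibly equal loops that pass through it. This graph is connected, and its cycle rank is
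$$h=k-L+1\ge0,\qquad\text{so that}\qquad\lambda^kD^L=(\lambda D)^kD^{1-h}.$$

Give each vertex a time $t_v\in[0,\beta]$. Give each edge an orientation, an integer $n_e$, and the displacement $\tau_e=t_{e_+}-t_{e_-}+n_e\beta$. The \emph{winding} of a closed path is its total displacement divided by $\beta$. Let $n_f$ be the winding of the boundary of the face $f$, so that $\sum_fn_f=0$. By \eqref{cov}, the planar series is
\begin{equation}\label{series}
W(\mu)=\frac{\beta gD}8+\sum_{\text{diagrams}}\frac{(-\lambda)^k(-2)^{k_\times}D^L}{4k}\int_{[0,\beta]^k}\ \sideset{}{'}\sum_{(n_e)}\ \prod_eG(\tau_e)\prod_fu_{n_f}\,dt .
\end{equation}
The prime means that $n_e\ne0$ for every edge whose two endpoints coincide. Indeed, in a planar diagram such an edge joins adjacent half-edges, and $\sum_av_{aacd}=(D-1)\delta_{cd}$. So its part $n_e=0$ cancels the quadratic vertex $-\frac g2\sum X_j^2$, as in case (a) of Section \ref{secSD}. The cancellation leaves only the first order constant $\beta gD/8$.

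Put $\nu=\frac12\sum_f|n_f|$. A \emph{bead} is a loop of degree two and winding zero whose two vertices are distinct, are not crossings, and differ from the root vertex. The two edges of a bead have the same length $|\tau_e|$. Let $\Lambda$ be the sum of all the $|\tau_e|$, where each bead contributes only one of its two edges. Then
\begin{equation}\label{Lambda}
\Lambda\ge\beta\nu .
\end{equation}
To see this, note that each side of an edge contributes at most $|\tau_e|$ to $\beta\sum_f|n_f|$. At a vertex of a bead, its two edges form a corner of a face. This face runs through both edges, and these two contributions cancel.

\begin{lem}\label{sum}
Let $|\beta-\log D|\le2$, $h_0\in\{0,1\}$ and $k_0\in\{1,2\}$. Then
$$\sum_{h\ge h_0,\ k\ge k_0}(1.02\lambda)^k\,2^{k_\times}D^L\int_{[0,\beta]^k}\ \sideset{}{'}\sum_{(n_e)}e^{0.9\Lambda}\prod_eG(\tau_e)\,dt\le Cg^{k_0}D^{1-h_0}\log D .$$
\end{lem}

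\noindent{\bf Proof.} We remove strings of beads, in the way vertices of degree two are removed in Wright's enumeration of sparse graphs \cite{Wr}.

A maximal string of $r$ beads has $r+1$ vertices. It cannot close up, because it avoids the root vertex. Replace it by a single non-crossing vertex. If the two neighbors of a bead lie on the same side of it, this contracts a face of degree two. If they lie on opposite sides, it joins two planar maps at a point. So we obtain a diagram, with the same $h$ and with, say, $k'$ vertices. Conversely, a string of $r$ beads can be inserted at a given vertex in at most $2^r$ ways.

Let $q$ be the number of loops with non-zero winding. We claim that
\begin{equation}\label{size}
k'\le2q+4h .
\end{equation}
Let $L_1$ and $L_2$ be the numbers of remaining loops of degree one and two. The degrees add up to $2k'$, and $\sum(\deg-2)=2h-2$. Since $\deg\le3(\deg-2)$ when $\deg\ge3$, we get
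$$k'\le2L_1+L_2+3h-3 .$$
Every loop of degree one has non-zero winding. A remaining loop of degree two has non-zero winding, or passes through the root vertex, or has a crossing. At most two loops pass through the root vertex. Any other loop of degree two is a simple closed curve, so each loop crosses it an even number of times. If it has a crossing, it is therefore attached by a double edge of the loop graph. There are at most $h+1$ such loops. This proves \eqref{size}.

We now fix a diagram and its set of beads, and distribute the factor $e^{0.9\Lambda}$. A bead gets the weight $\frac14e^{-1.1|\tau|}$, whose integral is $1/2.2$. Every other edge gets the weight $\frac12e^{-|\tau|/20}\cdot e^{-|\tau|/20}$. A loop with non-zero winding has length at least $\beta$, so the product of the last factors is at most $x^{q/20}$. By \eqref{size},
$$x^{q/20}D^{-h}\le D^{-h_0}(CD^{-1/40})^{(k'-4h_0)_+}.$$

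Sum over the $n_e$. An edge outside the beads becomes a kernel on $\R/\beta\Z$ whose integral and supremum are at most $C$. A string of $r\ge1$ beads becomes a kernel with integral $2.2^{-r}$ and supremum at most $C\,2.2^{-r}$. Integrating along a spanning tree bounds the time integral by $\beta C^{k'}\prod2.2^{-r}$, the product being over strings.

We have $(1.02\lambda D)^k\le g^{k_0}1.05^k$. The sum over the string at one vertex costs at most $\sum_r(2\cdot1.05/2.2)^r=22$. There are at most $C^{k'}$ diagrams with $k'$ vertices. The total is at most
$$g^{k_0}D^{1-h_0}\beta\sum_{k'}C^{k'}(CD^{-1/40})^{(k'-4h_0)_+},$$
and the last sum is bounded for large $D$.
\hfill$\square$

\subsection{The leading diagrams.}

Suppose that $h=0$. The loop graph is then a tree, and there are no crossings. There are at least two leaves, each with non-zero winding. So either $\Lambda\ge3\beta$, or the term is a \emph{chain}: two loops of degree one, with windings $\pm1$, joined by $r\ge0$ loops of degree two and winding zero.

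\begin{lem}\label{chain}
With $g'=\lambda D$, the chains contribute to \eqref{series} the amount
$$W_{\rm ch}=\beta Dx^2\Big(\frac{g'^{\,2}}{(2+g')(4+g')}\,\rho^4-\frac{g'}{4+g'}\big(\rho^2+\mathrm{Re}\,u_1^2\bar u_2\big)\Big).$$
\end{lem}

\noindent{\bf Proof.} A chain has $k=r+1$ and $L=r+2$. Its two end loops give $G(\beta)^2=x^2/4$. The time integral is $\beta(\int G^2)^r=\beta4^{-r}$. Each middle loop has its two neighbors either on the same side or on opposite sides. This gives $2^r$ configurations once an end is marked. A configuration with a marked end has no automorphism, so it has weight $\frac12$ in \eqref{series}.

Let $n,n'=\pm1$ be the windings of the faces inside the two end loops. In the one configuration where no middle loop separates its neighbors, the outer sides of the end loops belong to the same face. That face has winding $-n-n'$, and the faces give
$$\sum_{n,n'}u_nu_{n'}u_{-n-n'}=2\rho^2+2\,\mathrm{Re}\,u_1^2\bar u_2 .$$
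In the other $2^r-1$ configurations they belong to different faces, which give $\sum_{n,n'}|u_n|^2|u_{n'}|^2=4\rho^4$. All remaining faces have winding zero. Thus
\begin{equation}\label{chainsum}
W_{\rm ch}=-\frac{g'\beta Dx^2}8\sum_{r\ge0}\Big(-\frac{g'}4\Big)^r\Big(2\rho^2+2\,\mathrm{Re}\,u_1^2\bar u_2+4(2^r-1)\rho^4\Big).
\end{equation}
Summing the geometric series proves the lemma.
\hfill$\square$

\begin{rmk}\label{rmkMMM}
If all $2^r$ configurations in \eqref{chainsum} are given the factor $4\rho^4$, the coefficient of $\rho^4$ in $-W_{\rm ch}$ becomes $\beta Dx^2g'/(2+g')$. At $g'=1$ this is the positive coefficient $\beta Dx^2/3$ of \cite[(4.10)]{MMM}, where the generated mass is taken to be a scalar. It cannot be the true coefficient, because it has a term of first order in $g'$, while a planar diagram with one vertex has only three faces. The point is that the thermal part of $\frac1D\sum X_k^2$ is, to first order, $\frac x2(\bar u_1U+u_1U^{-1})$, which is not a scalar. At $g'=1$ its non-scalar part changes $\frac13$ into $\frac13-\frac25=-\frac1{15}$. The term $r=1$ of \eqref{chainsum} can be seen in the three-loop formula \cite[(A16)]{MY}, with the same sign and with twice our symmetry factor.
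\end{rmk}

\subsection{Proof of Theorem \ref{action}.}

By Lemma \ref{sum} the series \eqref{series} converges absolutely, uniformly in $\mu$. Hence $W$ is weakly continuous. A term with $\nu=0$ lifts from the circle $\R/\beta\Z$ to the line, so these terms add up to a constant multiple of $\beta$. We define $e_0$ and $I_\beta$ by
$$W=\beta\Big(\frac D2-e_0\Big)+W^\circ,\qquad I_\beta=\sum_{n\ge1}\frac{1-Dx^n}n|u_n|^2-W^\circ,$$
where $W^\circ$ is the sum of the terms with $\nu\ge1$.

By Proposition \ref{limit} and compactness, $W_N(U)$ is uniformly close, for large $N$, to the value of $W$ at the spectral measure of $U$. Under Haar measure, this spectral measure satisfies a large deviation principle with speed $N^2$ and rate
$$-\iint\log|z-z'|\,d\mu(z)d\mu(z')=\sum_{n\ge1}\frac{|u_n|^2}n,$$
by a theorem of Hiai and Petz \cite{HP}. Varadhan's lemma, applied to \eqref{FK}, gives the formula for $f$ and the large deviation principle for the holonomy.

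It remains to prove \eqref{landau}. We regard $W^\circ-W_{\rm ch}$ as a power series in the $u_n$, $n\ne0$. By \eqref{Lambda} and Lemma \ref{sum}, the moduli of its coefficients with a given $\nu$ add up to at most
\begin{equation}\label{coef}
Cg\big(x^{0.9\nu}+Dx^{0.9\max(\nu,3)}\big)\log D .
\end{equation}
The factor $g$ becomes $g^2$ for monomials which need at least two vertices. There are three kinds of monomials.
\begin{itemize}
\item The only monomial with $\nu=1$ is $\rho^2$. We let $A$ be its coefficient in $I_\beta$. Then $A=1-Dx+O(D^{-0.9}\log D)$.
\item The monomials $\rho^{2\nu}$ with $\nu\ge2$ need at least four faces, hence at least two vertices.
\item Every other monomial contains some $u_n$ with $2\le|n|\le\nu$, and $|u_n|\le\sqrt\nu\,\sigma$. Since $\sum n_f=0$, it contains either a second such factor or at least two factors $u_{\pm1}$. So its modulus is at most $\nu(\sigma^2+\sigma\rho^2)$.
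\end{itemize}
The degree of a monomial is at most $2\nu$, and $g'=g(1+O(1/D))$. With Lemma \ref{chain} we obtain
\begin{equation}\label{decomp}
I_\beta=A\rho^2+\sigma^2-B\rho^4+\sum_i\mathcal E_i,
\end{equation}
where the $\mathcal E_i$ are multiples of monomials and
\begin{equation}\label{err}
\sum_i\deg(\mathcal E_i)\,|\mathcal E_i|\le C\,\frac{\log D}D\big(\sigma^2+g\sigma\rho^2+g^2D^{-0.7}\rho^4\big)\le\eta(\sigma^2+B\rho^4).
\end{equation}
The last inequality holds for large $D$, because $B\ge cg^2\log D/D$ on $J$. This proves \eqref{landau}.
\hfill$\square$

\medskip
We shall also need the dependence on $\beta$.

\begin{lem}\label{deriv}
Uniformly in $\beta\in J$, in $g$, and in $\mu$ with $\sigma<\infty$,
$$\partial_\beta I_\beta(\mu)=Dx\rho^2+O(D^{-4/5}),\qquad A'(\beta)=Dx+O(D^{-4/5}).$$
\end{lem}

\noindent{\bf Proof.} After the substitution $t_v=\beta s_v$, each term of \eqref{series} is analytic in $\beta$. Let $\beta$ be complex and within distance one of $J$. The modulus of a term is at most its modulus at $\mathrm{Re}\,\beta$ times $(|\beta|/\mathrm{Re}\,\beta)^k\le1.02^k$. Lemma \ref{sum} allows for this factor, so \eqref{coef} still holds. Together with Lemma \ref{chain}, this shows that $W^\circ$ and its coefficient of $\rho^2$ are $O(D^{-4/5})$ for these $\beta$. Cauchy's estimate gives the result.
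\hfill$\square$

\section{The phase transition}\label{sectrans}

We now minimize $I_\beta$. Let $\mu_*$ be the measure with density $(1+\cos\theta)/2\pi$. It has $\rho=\frac12$ and $\sigma=0$, so by \eqref{landau}
\begin{equation}\label{star}
I_\beta(\mu_*)\le\frac A4-(1-\eta)\frac B{16}.
\end{equation}

\begin{lem}\label{jump}
Let $\beta\in J$. Every non-uniform minimizer of $I_\beta$ has $\rho^2>\frac14-\eta$, and its support is not the whole circle.
\end{lem}

\noindent{\bf Proof.} Let $\mu$ be such a minimizer. The uniform measure has $I_\beta=0$, so $I_\beta(\mu)\le0$. By \eqref{landau}, this implies $\rho>0$ and $A\le(1+\eta)B\rho^2$. Suppose that $\rho^2\le\frac14-\eta$. Then \eqref{landau} and \eqref{star} give
\begin{align*}
I_\beta(\mu)-I_\beta(\mu_*)&\ge-(1+\eta)B\rho^2\big(\tfrac14-\rho^2\big)-(1+\eta)B\rho^4+(1-\eta)\frac B{16}\\
&=\frac B{16}\big(1-\eta-4(1+\eta)\rho^2\big)>0,
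\end{align*}
which is impossible.

Suppose next that $\mu$ has full support. The function $I_\beta$ is the logarithmic energy, which is convex, plus a differentiable function. Hence $\mu$ is the equilibrium measure in the continuous external field given by the derivative of that function at $\mu$. The total potential of an equilibrium measure is constant quasi-everywhere on its support \cite[Theorem I.1.3]{ST}, and so here almost everywhere on the circle. Taking Fourier coefficients gives $\partial I_\beta/\partial u_n=0$ for all $n\ne0$.

Multiply these equations by $u_n$, and sum first over $|n|\ge2$ and then over all $n\ne0$. By \eqref{decomp} and \eqref{err},
$$2\sigma^2\le\eta(\sigma^2+B\rho^4),\qquad|2A\rho^2+2\sigma^2-4B\rho^4|\le\eta(\sigma^2+B\rho^4).$$
With \eqref{landau} this yields $I_\beta(\mu)=(1+O(\eta))B\rho^4>0$, again a contradiction.
\hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Let
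$$\Phi(\beta)=\min\big\{I_\beta(\mu):\rho^2\ge\tfrac14-\eta\big\}.$$
By Lemma \ref{jump}, $\min I_\beta=\min(0,\Phi(\beta))$. By Lemma \ref{deriv}, both $\Phi$ and $A$ are continuous and strictly increasing on $J$. By \eqref{landau} and \eqref{star}, both are negative at the left endpoint and positive at the right endpoint. Let $\beta_c$ and $\beta_H$ be their zeros. Lemma \ref{jump} now gives (i) for $\beta\in J$, all of (ii), and (iii) except for the upper bound on $\rho$.

Let $\mu$ be a non-uniform minimizer at $\beta_c$, so that $I_{\beta_c}(\mu)=0\le I_{\beta_c}(\mu_*)$. By \eqref{landau} and \eqref{star},
$$(1-\eta)\frac B4\le A\le(1+\eta)B\rho^2,\qquad(1-\eta)\sigma^2\le(1+\eta)B=o_D(1).$$
Any weak limit of such measures as $D\to\infty$ has $\sigma=0$. It thus has density $(1+2\rho\cos(\theta-\theta_0))/2\pi$, which forces $\rho\le\frac12$. Hence $\rho=\frac12+o_D(1)$, and (iii) is proved.

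It follows that $A(\beta_c)=(\frac14+o_D(1))B(\beta_c)$. The estimates on $A$ and $A'$ give $\beta_H=\log D+O(D^{-4/5})$ and $\beta_c-\beta_H=(\frac14+o_D(1))B(\beta_c)$. This is (v).

The function $f$ is convex, so it has one-sided derivatives. For $\beta<\beta_c$ let $\mu_\beta$ be a minimizer of $I_\beta$. With $\mu$ as above,
$$I_{\beta_c}(\mu)-I_\beta(\mu)\le\Phi(\beta_c)-\Phi(\beta)\le I_{\beta_c}(\mu_\beta)-I_\beta(\mu_\beta).$$
As $\beta\uparrow\beta_c$, every limit point of $\mu_\beta$ is a non-uniform minimizer at $\beta_c$. By Lemma \ref{deriv} and (iii), $\Phi'(\beta_c-)=\frac14+o_D(1)$. Since $f=-\beta e_0-\Phi$ to the left of $\beta_c$ and $f=-\beta e_0$ to the right, we obtain (iv).

It remains to extend (i) to the right of $J$. The functions $f_N=N^{-2}\log Z_N$ are convex. Also $f_N(\beta)/\beta$ is non-increasing, because $Z_N(\beta)^{1/\beta}$ is the $\ell^\beta$ norm of the eigenvalues of $e^{-H}$ on invariant states. Fix $\beta_1\in(\beta_c,\log D+1)$. For $\beta\ge\beta_1$,
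$$f_N(\beta_1)+(\beta-\beta_1)f_N'(\beta_1)\le f_N(\beta)\le\frac\beta{\beta_1}f_N(\beta_1).$$
By convexity $f_N'(\beta_1)\to-e_0$, so both bounds converge to $-\beta e_0$.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AMMPV} O. Aharony, J. Marsano, S. Minwalla, K. Papadodimas and M. Van Raamsdonk, The Hagedorn/deconfinement phase transition in weakly coupled large $N$ gauge theories, \emph{Adv. Theor. Math. Phys.} 8 (2004).

\bibitem{AMMPVW} O. Aharony, J. Marsano, S. Minwalla, K. Papadodimas, M. Van Raamsdonk and T. Wiseman, The phase structure of low dimensional large $N$ gauge theories on tori, arXiv:hep-th/0508077.

\bibitem{AMMW} O. Aharony, J. Marsano, S. Minwalla and T. Wiseman, Black hole--black string phase transitions in thermal $1+1$-dimensional supersymmetric Yang--Mills theory on a circle, \emph{Class. Quantum Grav.} 21 (2004).

\bibitem{AMT} T. Azuma, T. Morita and S. Takeuchi, Hagedorn instability in dimensionally reduced large-$N$ gauge theories as Gregory--Laflamme and Rayleigh--Plateau instabilities, \emph{Phys. Rev. Lett.} 113 (2014).

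\bibitem{BBH} G. Bergner, N. Bodendorfer, M. Hanada, E. Rinaldi, A. Sch\"afer and P. Vranas, Thermal phase transition in Yang--Mills matrix model, arXiv:1909.04592.

\bibitem{BIPZ} E. Br\'ezin, C. Itzykson, G. Parisi and J.-B. Zuber, Planar diagrams, \emph{Comm. Math. Phys.} 59 (1978).

\bibitem{GM} A. Guionnet and E. Maurel-Segala, Combinatorial aspects of matrix models, \emph{ALEA} 1 (2006).

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, Free diffusions and matrix models with strictly convex interaction, \emph{Geom. Funct. Anal.} 18 (2009).

\bibitem{HP} F. Hiai and D. Petz, A large deviation theorem for the empirical eigenvalue distribution of random unitary matrices, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36 (2000).

\bibitem{HNT} T. Hotta, J. Nishimura and A. Tsuchiya, Dynamical aspects of large $N$ reduced models, \emph{Nucl. Phys. B} 545 (1999).

\bibitem{KNT} N. Kawahara, J. Nishimura and S. Takeuchi, Phase structure of matrix quantum mechanics at finite temperature, arXiv:0706.3517.

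\bibitem{MMM} G. Mandal, M. Mahato and T. Morita, Phases of one dimensional large $N$ gauge theory in a $1/D$ expansion, arXiv:0910.4526.

\bibitem{Ma} V. Maz'ya, \emph{Sobolev Spaces}, Springer, 1985.

\bibitem{MY} T. Morita and H. Yoshida, Critical dimension and negative specific heat in one-dimensional large-$N$ reduced models, arXiv:2001.02109.

\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Si} B. Simon, Some quantum operators with discrete spectrum but classically continuous spectrum, \emph{Ann. Physics} 146 (1983).

\bibitem{Wr} E. M. Wright, The number of connected sparsely edged graphs, \emph{J. Graph Theory} 1 (1977).

\end{thebibliography}

\end{document}
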